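# Finite Hamiltonian symmetries of four-manifolds: linearization, algebraicity and circle actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite group of symplectomorphisms of $\mathbb{CP}^2$ is conjugate to a subgroup of $PU(3)$. Every homologically trivial finite symplectic action on a rational or ruled four-manifold is algebraic. On each such symplectic manifold, every Hamiltonian diffeomorphism of sufficiently large finite order lies in a Hamiltonian circle action. In contrast, for every $r\ge2$ there is a symplectic rational surface with a Hamiltonian diffeomorphism of order $r$ and no symplectic circle action at all.

## 1. Results

Manifolds are closed and connected, actions are effective, and "rational or ruled" includes all blow-ups. We study two questions. Are finite symplectic actions on these manifolds holomorphic? And, as Kędra asked, does every finite cyclic subgroup of $\mathrm{Ham}$ lie in a circle subgroup?

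**Previous work.**

- Chen [Ch, Theorem 2.5] linearized the finite subgroups of $\mathrm{Symp}(\mathbb{CP}^2)$ that are cyclic, or metacyclic with a fixed point. He asked whether pseudofree metacyclic actions without a fixed point are even smoothly linear.
- Chiang and Kessler [CK1] extended homologically trivial cyclic actions on $S^2$-bundles over $S^2$ to circle actions. In [CK2] they found an involution of a rational surface that does not extend. It is Hamiltonian [LLW], but the manifold admits other circle actions.
- Chen, Li and Wu [CLW] showed that minimal symplectic rational $G$-surfaces with $b_2\ge3$ are conic bundles or monotone del Pezzo surfaces, and constrained the groups $G$.
- Lindsay and Zhang [LiZ] extended homologically trivial cyclic actions of order $>2$ on $S^2$-bundles over a base of genus $\ge2$, after changing the symplectic form. They note that no non-extendable action of order $>2$ was known on a rational surface.
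- Bai, Shelukhin, Wilkins and Xu [BSWX] proved that Hamiltonian torsion implies geometric uniruledness, a variant of [MS, Problem 24].

**Theorem A.** *Let a finite group $G$ act symplectically on a rational or ruled four-manifold $(X,\omega)$.*

1. *If $X=\mathbb{CP}^2$, the action is symplectically conjugate to that of a subgroup of $PU(3)$. If $X$ is an $S^2$-bundle over $S^2$, then $\omega$ is Kähler for a $G$-invariant complex structure.*
2. *Suppose that $G$ acts trivially on $H_2(X)$, or that $X$ is irrational, or that $X$ is a symplectic $G$-conic bundle in the sense of [CLW]. Then $G$ preserves a complex structure making $X$ a projective surface, and $\omega$ is joined to a Kähler form by a path of $G$-invariant symplectic forms.*

**Theorem B.** *For every rational or ruled $(X,\omega)$ there is a number $r_0$ with the following property. Every symplectomorphism of finite order $r>r_0$ that acts trivially on homology and has a fixed point lies in a Hamiltonian circle action on $(X,\omega)$.*

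**Theorem C.** *For every $r\ge2$ there is a symplectic rational surface that has a Hamiltonian diffeomorphism of order $r$ and admits no nontrivial symplectic circle action.*

**Corollary D.** *Let $(X,\omega)$ be any symplectic four-manifold. Every nontrivial finite subgroup of $\mathrm{Ham}(X,\omega)$ preserves a projective complex structure. Kędra's question has a positive answer on $(X,\omega)$ for all but finitely many orders. In particular, $(X,\omega)$ has a Hamiltonian circle action if and only if $\mathrm{Ham}(X,\omega)$ has elements of arbitrarily large finite order.*

*Proof.* If $\mathrm{Ham}$ has torsion, then by [BSWX] there is a $J$-sphere through every point, for every compatible $J$. For generic $J$ this gives a simple sphere with $c_1\geq2$, so $X$ is rational or ruled [Mc2]. Hamiltonian diffeomorphisms are homologically trivial and have fixed points, so Theorems A and B apply. ∎

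This is our only use of [BSWX]. The involutions of [LiZ] that are not holomorphic for the product structure on $C\times\mathbb P^1$ are, by Theorem A, holomorphic for another complex structure.

Among minimal symplectic rational $G$-surfaces, we leave open the monotone del Pezzo surfaces of degree $\le6$ with $\operatorname{rk}H^2(X)^G=1$. Those groups do not lie in $\mathrm{Ham}$.

We freely use Gromov compactness, positivity of intersections, adjunction, automatic transversality, and the basic theory of rational and ruled symplectic manifolds [Mc1, LL, MS].

## 2. Deforming invariant almost complex structures

A *$G$-surface* $(X,J)$ is a four-manifold with a $G$-invariant almost complex structure tamed by some symplectic form. We average the form, and make all other choices equivariantly.

Let $D$ be an invariant $J$-curve, possibly empty. A *deformation* of $(X,J,D)$ is a path $J_t$ of invariant tamed structures, starting at $J$, for which $D$ stays holomorphic. It is *in class $a$* if each $J_t$ is tamed by a form in class $a$.

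Taming is an open and convex condition. So a deformation joins any invariant form taming $J_0$ to any invariant form taming $J_1$, through invariant symplectic forms. If the deformation and both forms are in class $a$, Moser's argument gives an equivariant symplectomorphism.

To interpolate between structures tamed by one form $\omega$, take a pointwise convex combination $A$ and replace it by
$$\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}(x-A)^{-1}dx=A(-A^2)^{-1/2}$$
(compare [Go]). The result is $\omega$-tame, since $\omega(v,(x-A)^{-1}v)=\omega(w,Aw)>0$ for $v=(x-A)w\neq0$. Common holomorphic curves stay holomorphic.

**Lemma 2.1 (straightening).** *Let $J$ be integrable near an invariant finite union $R$ of points and curves. Let $D$ be an invariant finite union of points and embedded $J$-curves. Suppose that at each singular point of $D$ outside $R$, the branches are linear in some equivariant smooth chart.*

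*Then a $C^0$-small change of $J$, supported away from $R$, makes it integrable near $R\cup D$ and keeps $D$ holomorphic. If $R=\emptyset$ and $D$ has normal crossings, this can be done along a deformation.*

*Proof.* At the isolated and singular points $p\notin R$ of $D$, interpolate to the constant structure $J(p)$ in the chart. Now $J$ is integrable near the finite set $P$ consisting of these points and the points where components of $D$ not contained in $R$ meet $R$.

For each such component $C$, choose a tubular neighbourhood $N_C\supset U\to X$ that is complex linear along $C$ and holomorphic near $P$ in local trivializations of $N_C$. Extend these trivializations to a holomorphic structure on $N_C$. The resulting integrable structure agrees with $J$ along $C$ and near $P$. Interpolate in a thin neighbourhood of $C$. All choices can be made in families. ∎

**Lemma 2.2 (taming).** *Let $\omega$ tame $J$, and let $J$ be integrable near an invariant finite union $R$ of points and embedded curves.*

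1. *There is a cohomologous taming form that is Kähler near $R$.*
2. *Contracting an invariant disjoint union of $(-1)$-spheres in $R$ gives a $G$-surface, tamed in the push-forward class.*
3. *Let $N\lhd G$ act freely off $R$, and let $Z\to X/N$ be an equivariant resolution that is an isomorphism off $R/N$. Then $Z$ is a $G/N$-surface. It is tamed in the class induced by $[\omega]$ minus an arbitrarily small exceptional class.*

*Proof.* (1) Suppose $\kappa=\omega+d\alpha$ is Kähler near a submanifold, with $|\alpha|=O(\rho)$, where $\rho$ is the distance to it. For a cutoff $\chi$ with $|d\chi|\le\epsilon/\rho$, the form $\omega+d(\chi\alpha)$ tames $J$ and equals $\kappa$ near the submanifold. Apply this first at a finite set that contains the singular points of $R$ and meets every component.

Let $C'$ be a curve component with small discs around these points removed. It has a neighbourhood biholomorphic to one of $C'\times0$ in $C'\times\mathbb C$ [Siu]. In coordinates $(z,w)$, write $\omega=dd^cu$ near $\partial C'$ and put
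$$\kappa=\mathrm{pr}^*(\omega|_{C'})+dd^c\big(\beta(z)(u(z,w)-u(z,0))+\lambda\psi(z)|w|^2\big).$$
Here $\beta$ is a cutoff equal to $1$ near $\partial C'$, and $\psi\ge0$ vanishes near $\partial C'$ and is positive on $\operatorname{supp}(1-\beta)$. For large $\lambda$, the form $\kappa$ is Kähler near $C'$. The difference $\kappa-\omega$ vanishes near $\partial C'$ and restricts to zero on $C'$, so its radial primitive is $O(|w|)$. Cut off as above and average.

(2) Use (1). Near the image point of a contracted sphere, the form is $dd^cu$ with $u\to-\infty$. Replace $u$ by a regularized maximum of $u$ and $|z|^2-c$, with $c\gg0$.

(3) Use (1) again. The form descends to $X/N$ with continuous strictly plurisubharmonic local potentials near $R/N$. Pull it back to $Z$. Choose an exceptional divisor $E$ with $-E$ relatively ample, and add a small multiple of a curvature form of $\mathcal O(-E)$ supported near the exceptional set and positive along it.

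Near the preimage of $R/N$ we obtain a strictly positive current with continuous potentials, smooth off that preimage. Richberg's regularization [Ri] smooths it there without changing it farther away. ∎

**Lemma 2.3 (blowing down).** *Let $\hat X\to X$ be an equivariant iterated blow-up over points near which $J$ is integrable, with exceptional divisor $E$. If $(\hat X,\hat J,E)$ deforms to an integrable $\hat I$, then $(X,J)$ deforms to a structure equivariantly biholomorphic to the contraction of $E$ in $(\hat X,\hat I)$. A deformation in a fixed class gives one in the push-forward class.*

*Proof.* Contract one orbit of $(-1)$-spheres at a time. Each meets at most two other branches of $E$.

As in Lemma 2.1, choose a family of tubular neighbourhoods of these spheres, $J_t$-linear along them, in which the other branches are fibres. Choose also holomorphic structures on the normal bundles. At $t=0,1$ the neighbourhoods can be taken holomorphic, by linearizing the stabilizer and the branches at the contracted point. Interpolation gives a $C^0$-close path with the same endpoints, modelled on $\mathcal O(-1)$ near these spheres.

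Contracting the zero sections gives a smooth family of $G$-manifolds with normal crossing divisors, which is smoothly trivial. Its members are tamed in the required classes by Lemma 2.2(2). ∎

The next lemma is a version of McDuff's inflation argument [Mc3].

**Lemma 2.4 (fixing the class).** *Let $D=\bigcup D_i$ have normal crossings, with components spanning $H_2(X;\mathbb R)$. Let $a=\sum a_iD_i$ be an invariant class with all $a_i>0$ and all $a\cdot D_i>0$. If the endpoints of a deformation of $(X,J,D)$ are tamed in class $a$, then they are joined by a deformation of $(X,J,D)$ in class $a$.*

*Proof.* By Lemma 2.1 we may assume that every $J_t$ is integrable near $D$; the small changes at the endpoints are in class $a$. Fix $t$ and a taming form $\omega_t$. For large $\lambda$ we can write $\lambda a-[\omega_t]=\sum b_iD_i$, where all $b_i>0$ and this class is positive on each $D_i$.

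The class is thus ample on $D$. So the bundles $\mathcal O(D_i)$ have metrics for which $\theta=\sum b_ic_1(\mathcal O(D_i))$ is positive near $D$ (see [DP, §3]). For the canonical sections $s_i$, the function $\varphi=-\sum b_i\log|s_i|^2$ is plurisubharmonic on a punctured neighbourhood of $D$ and tends to $+\infty$ along $D$.

Let $\eta=dd^c\max(\varphi,c)$, with the maximum regularized and $c\gg0$. It extends by $\theta$ across $D$ and by zero away from $D$. It is a closed semipositive form in class $\sum b_iD_i$. Hence $(\omega_t+\eta)/\lambda$ tames $J_t$ and has class $a$. ∎

## 3. Rulings

A *fibre class* is the class $F$ of an embedded symplectic sphere of square zero. It is *$J$-nef* if $F\cdot C\ge0$ for every $J$-curve $C$. We use the following known facts ([Mc1], [LZ, Theorem 1.5], [Zh]).

If $F$ is $J$-nef, every point lies on a unique curve in class $F$. Finitely many of these curves are reducible, and they are trees of embedded spheres. The others form a smooth sphere bundle.

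After straightening near the reducible fibres, these fibres contract holomorphically to spheres of square zero. We obtain a smooth map $\pi:X\to B$, holomorphic near the straightened fibres, which we call a *ruling*. It is equivariant if $F$ is invariant.

**Lemma 3.1.** *A rational or ruled $(X,\omega)$ other than $\mathbb{CP}^2$ has a fibre class that is nef for every $\omega$-tame $J$. If $X$ is irrational, the fibre class is unique.*

*Proof.* If $X$ is irrational, $F$ pairs trivially with every spherical class. This gives uniqueness. It also gives nefness, because $F$ is always represented by a union of $J$-spheres.

For rational $X$, use induction on $b_2$. The case $b_2=2$ is due to Gromov and McDuff. For $b_2\ge3$, an exceptional class $E$ of minimal area has an embedded $J$-holomorphic representative for every tame $J$ [Pi, Lemma 1.2]. Its representatives are symplectically isotopic, so the blow-down $X'$ is independent of $J$. Let $F$ be the pull-back of the class $F'$ chosen on $X'$. Then $F\cdot E=0$.

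Any other irreducible $J$-curve $C$ can be perturbed to a positively immersed symplectic surface meeting $E$ orthogonally. After blowing down and perturbing again, it becomes holomorphic for a tame structure on $X'$. Hence $F\cdot C\ge0$. ∎

**Lemma 3.2 (after Thurston and Gompf [Go]).** *Let $(X,J)$ be a $G$-surface, $I$ another invariant almost complex structure, and $\pi:X\to B$ an equivariant map to an oriented surface. Suppose that near finitely many fibres, $I=J$ and $\pi$ is holomorphic. Suppose that elsewhere $\pi$ is a submersion whose fibres are holomorphic for both structures, which induce the same orientations on fibres and base. Then $J$ deforms to $I$, preserving every common holomorphic curve.*

*Proof.* Let $\omega$ tame $J$, and let $\sigma$ be an invariant area form on $B$. For both structures, $\pi^*\sigma$ is semipositive, and positive on nonvertical complex lines. The form $\omega$ tames $I$ near the special fibres and on vertical vectors. By compactness, $\omega+\lambda\pi^*\sigma$ tames both structures for large $\lambda$. Interpolate. ∎

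**Proposition 3.3.** *Let $\pi:X\to B$ be an equivariant ruling, and let $H$ be an invariant union of at most two disjoint $J$-holomorphic sections. Then $J$ deforms to an integrable structure, preserving $H$ and all fibres.*

*Proof.* Extend the complex structure near the special values to an invariant one on $B$. Over the regular values, the complex structures on the fibres define a smooth $PGL_2(\mathbb C)$-bundle. The sections reduce its structure group to the complex subgroup preserving a set of at most two points.

A $(0,1)$-connection on this bundle defines a complex structure on the total space, which is integrable because $B$ is a curve. Near the special fibres, $J$ is given by such a connection. Extend it by a partition of unity, average, and apply Lemma 3.2. ∎

**Proof of Theorem A(2).** Each hypothesis provides an invariant $\omega$-tame $J$ with an invariant nef fibre class. Apply Proposition 3.3. The resulting complex surface has even $b_1$ and $p_g=0$, so it is projective. It has an invariant Kähler form by averaging. ∎

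**Proof of Theorem A(1) for bundles.** Choose an invariant $\omega$-tame $J$. If there is a negative curve, it is the unique negative section $S$, so it is invariant. Apply Proposition 3.3 with $H=S$. The class $[\omega]$ is positive on $S$ and $F$. Hence it is a Kähler class on the resulting Hirzebruch surface, and a positive combination of $S$ and $F$. Apply Lemma 2.4 to the union of $S$ and an orbit of fibres, and then Moser's argument.

Otherwise $X=S^2\times S^2$ has two transverse rulings $\pi_1,\pi_2$, which $G$ preserves as a pair. An invariant form $\pi_1^*\sigma_1+\pi_2^*\sigma_2$ in class $[\omega]$ tames $J$ and is Kähler for an invariant product structure. Apply Moser's argument. ∎

## 4. Rulings with four marked points

Four points on a sphere have a modulus, which need not vary holomorphically along a ruling. An Euler characteristic identity will let us make it holomorphic. The use of the $j$-invariant is inspired by the work of Orevkov and Degtyarev on trigonal curves.

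Let $Z\to X/N$ be as in Lemma 2.2(3), and put $W=G/N$. Let $\pi:Z\to B$ be a $W$-equivariant ruling. Let $H$ be an invariant curve without fibre components, with $H\cdot F=4$, and let $P\subset B$ be finite and invariant. Assume:

- **(i)** The set $H\cup\pi^{-1}(P)$ contains all exceptional and branch curves, and $J$ is integrable near it.
- **(ii)** Over $B^\circ=B\setminus P$ the fibres are smooth and meet $H$ in four distinct points. Let $j:B^\circ\to\mathbb C$ be their $j$-invariant.
- **(iii)** Each point of $P$ is a pole of $j$ or a *cone point* of some order $m$. Over a cone point, $Z$ is locally a resolution of $(\Delta\times\mathbb P^1)/\mu_m$, where $\mu_m$ rotates the disc $\Delta$ faithfully, and $H$ lifts to four disjoint sections. Cone points occur only if $W=1$.
- **(iv)** The orbifold $O=B\setminus\{\text{poles}\}$ has $\chi(O)=-d/6<0$, where $d$ is the total order of the poles.

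**Proposition 4.1.** *Under these assumptions, $(X,J)$ deforms to an integrable structure.*

*Proof.* The Teichmüller space of the four-pointed sphere is the half-plane $\mathbb H$, and its mapping class group acts through $PSL_2(\mathbb Z)$. So the fibres define a smooth period map $\tau:\tilde O\to\mathbb H$ on the universal orbifold cover. It is holomorphic near $P$.

Let $\Gamma$ be the Fuchsian lattice of all lifts to $\tilde O$ of the maps induced by $W$. Since $\tau$ is nonconstant, it is equivariant for a unique homomorphism $\rho:\Gamma\to PSL_2(\mathbb Z)$.

*Step 1: $\rho$ is induced by a diffeomorphism.* Choose a torsion-free subgroup $\Gamma_1\subset\pi_1^{\rm orb}(O)$ of finite index $e$ that maps into the level two subgroup $\Gamma(2)$. Then $\tau$ induces a proper map
$$\Sigma=\tilde O/\Gamma_1\longrightarrow\Sigma'=\mathbb H/\Gamma(2),$$
which is a covering near the ends. Counting poles shows that its degree is $k=ed/6$. By (iv), $\chi(\Sigma)=k\chi(\Sigma')$.

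Truncate the ends and double both surfaces. A map of nonzero degree between closed oriented surfaces is homotopic to a pinch followed by a branched covering [Ed]. The equality of Euler characteristics forces our doubled map to be homotopic to a covering. Hence $\rho$ is injective on $\Gamma_1$. It is injective on $\Gamma$ too, since $\Gamma$ has no nontrivial finite normal subgroup.

The image has finite index because $k\neq0$. By Euler characteristics, $\Sigma\to\mathbb H/\rho(\Gamma_1)$ has degree one. It therefore matches the ends bijectively, each with degree $+1$. A type-preserving isomorphism of Fuchsian lattices is geometric (Fenchel–Nielsen; see [Ma]). So there is an orientation-preserving $\rho$-equivariant diffeomorphism $\tau':\tilde O\to\mathbb H$.

*Step 2: we may assume $\tau'=\tau$ near $P$.* First we arrange $d\tau\ne0$ at each cone point. Use coordinates $(t,w)$ on $\Delta\times\mathbb P^1$ in which $\mu_m$ acts linearly. By Step 1, it acts on $T_{\tau(0)}\mathbb H$ by the same character as on $\Delta$.

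So there is a Beltrami differential $\nu(w)$ such that $t\nu$ is invariant and $\nu$ represents a nonzero tangent vector to Teichmüller space. We may take it supported away from the marked and fixed points. Deform the fibres by $\epsilon t\nu$, cut off away from $t=0$. This small change lifts to $X$, is integrable near $t=0$, and makes $d\tau(0)\ne0$.

Now, near each point of $P$, both $\tau$ and $\tau'$ induce orientation-preserving embeddings onto neighbourhoods of the same cusp or cone point of $\mathbb H/\rho(\Gamma)$. After isotoping $\tau'$ and twisting around these points, we have $\tau'=\tau$ there.

Pull back the complex structure of $\mathbb H$ by $\tau'$. This gives a $W$-invariant complex structure on $B$, unchanged near $P$.

*Step 3: we realize $\tau'$ on the fibres.* For $b\in B^\circ$, Teichmüller's theorem identifies the Teichmüller space of the fibre with the disc of Beltrami differentials $\nu=c\,\bar q/|q|$, $|c|<1$. Here $q$ spans the quadratic differentials with simple poles at the four points.

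Let $\beta$ be an invariant cutoff on $Z$ that vanishes near $H$. As the support of $1-\beta$ shrinks to $H$, the holomorphic maps $\nu\mapsto[\beta\nu]$ converge locally uniformly to the identity. The convergence is uniform for $b$ in compact sets, and $\tau'=\tau$ outside a compact subset of $B^\circ$.

By Rouché's theorem, for suitable $\beta$ the equation $[\beta\nu_b]=\tau'(b)$ has a unique solution in a fixed smaller disc, and this solution is nondegenerate. So $\nu_b$ is smooth in $b$, equivariant, and zero near $P$. Give the fibres the complex structures $\beta\nu_b$. They are unchanged near $H$.

Locally over $B^\circ$, identify each fibre with $\mathbb P^1$ by sending three marked points to $0,1,\infty$. The fourth point now moves holomorphically. These charts therefore define an invariant integrable structure $I$ on $Z$. It equals $J$ near $\pi^{-1}(P)$, and $H$ is $I$-holomorphic.

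*Step 4: we return to $X$.* Let $\hat X$ be the minimal resolution of the normal branched $N$-cover of $Z$ determined by $X$. It is an equivariant iterated blow-up of $X$, and its exceptional curves lie over $H\cup\pi^{-1}(P)$.

We check that $I$ lifts smoothly over $H\cap\pi^{-1}(B^\circ)$. Let $z$ be a holomorphic coordinate on $B$, and let $w$ be a local $J$-holomorphic equation for $H$. The $(0,1)$-vectors of $I$ are spanned by $\partial_{\bar w}$ and $\partial_{\bar z}+f\partial_w$. Integrability makes $f$ holomorphic in $w$, and $f(z,0)=0$ because $H$ is holomorphic. Under $w=u^n$, the field $f\partial_w$ becomes $\frac{f}{nw}\,u\partial_u$, which is smooth.

Apply Lemma 3.2 to $\hat X\to B$, and then Lemma 2.3. ∎

## 5. The projective plane

Let $X=\mathbb{CP}^2$ with an invariant $\omega$-tame $J$. It suffices to deform $J$ to an integrable structure. The resulting surface is then biholomorphic to $\mathbb P^2$, and $G$ preserves a Fubini–Study form on it. Since $b_2=1$, rescaling and Moser's argument give the conjugacy.

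If $G$ fixes a point, straighten there and blow up. The $J$-lines through the point give a ruling with the exceptional curve as a section. Proposition 3.3 and Lemma 2.3 show that **every action with a fixed point is linear**. This includes cyclic groups, by Lefschetz, and $p$-groups for $p\ne3$, since $\chi(X)=3$.

By Hambleton–Lee and Wilczyński [HL, Wi], $G$ is abstractly isomorphic to a subgroup of $PGL_3(\mathbb C)$. By the classical list of these groups [DI, §4], a nontrivial $G$ satisfies one of the following:

- **(α)** It has a nontrivial normal subgroup $A$ that is cyclic, or is an abelian $p$-group with $p\neq3$.
- **(β)** It has a normal subgroup $N=(\mathbb Z/3)^2\rtimes\{\pm1\}$, or $G=N$ is one of $A_5$, $PSL_2(7)$, $A_6$.

The non-free locus of $G$ consists of points and embedded $J$-curves, and is linear in equivariant charts. We always straighten near it.

Before applying Proposition 4.1, we also straighten near the special fibres in $Z$, relative to the set already straightened. This change lifts to $X$ and keeps those fibres. The descriptions below hold equally for the new structure.

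### 5.1. Case (α)

The group $A$ is linear and diagonal. Its fixed set is either a point and a line, or three points. We may assume that $G$ has no fixed point, so it permutes three points transitively. They do not lie on a $J$-line, since $A$ would fix that line pointwise. They therefore span an invariant triangle of $J$-lines. Straighten near the triangle first, and then near the non-free locus.

Enlarge $A$ to the kernel of $G\to S_3$. It is abelian, since it preserves the two sides at a vertex. Its elements are linear, so it acts freely off the triangle.

The sides have square $1$, so the representation of $A$ at one vertex determines those at the other two, exactly as for a diagonal action. Hence the triangle gives a cycle of spheres in the minimal resolution of $X/A$ with the self-intersections of a toric boundary.

The group $G/A$, which is $\mathbb Z/3$ or $S_3$, acts on the corresponding fan. Identify its lattice with $\mathbb Z[\zeta_3]$, with an element of order three acting by $\zeta_3$. Then $G/A$ either preserves $\{1,\zeta_3,\zeta_3^2\}$ or acts simply transitively on the six units. Equivariant blow-ups and blow-downs at nodes lead to a $G/A$-surface $X_1$ whose fan has these three or six rays.

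**Three rays.** Here $X_1$ is $\mathbb{CP}^2$ with a triangle of lines. The subgroup $\mathbb Z/3$ has an odd number of isolated fixed points, so $G/A$ fixes a point $p$. This point lies off the triangle.

Take $N=A$, and let $Z$ be a common resolution of $X/A$ and $X_1$, blown up at $p$. Use the ruling by lines through $p$. Let $H$ consist of the three sides and the exceptional curve over $p$. The special fibres are those through the vertices, and $j$ has a double pole at each. So $d=6$ and $\chi(O)=-1$, and Proposition 4.1 applies.

**Six rays.** Here $X_1$ contains a hexagon of $(-1)$-spheres that spans its homology. Sums of adjacent sides give three fibre classes $F_i$, with $F_i\cdot F_k=1$ for $i\neq k$.

An involution in $S_3$ fixes two opposite vertices. Contract the two sides not containing them. The involution then exchanges the two rulings of $S^2\times S^2$, so its fixed set is a graph: a sphere in a class $F_i+F_k$. Two such spheres have intersection number $3$. They meet transversally, at points where $S_3$ acts by its reflection representation. An element of order three has no fixed point on the hexagon, hence no fixed curve. Its Lefschetz number is $3$, so it fixes only these three points.

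Thus $Y=X_1/S_3$ is smooth, with $b_2=1$. The hexagon maps to a sphere $\ell$ of square $1$, so $Y=\mathbb{CP}^2$. The branch curve $Q$ is rational, has three ordinary cusps and no other singularities, and meets $\ell$ in two simple tangencies. So $Q$ is a quartic.

Blow up one tangency point $q$, with exceptional curve $S$. Use the ruling by lines through $q$, and put $H=S\cup Q$. The degree three map from the normalization of $Q$ to the base has total ramification $4$. The three cusps and the second tangency account for all of it.

At each cusp, two marked points approach each other like $t^{3/2}$, so $j$ has a pole of order $3$. At the fibre $\ell$, one pair approaches like $t$ and the other like $t^{1/2}$, which again gives order $3$. Hence $d=12$ and $\chi(O)=-2$.

Take $N=G$ and a minimal common resolution $Z$ of $X/G$ and $\mathrm{Bl}_qY$. Near the vertex over $q$, the quotient coordinates are $(x+y,xy)$. Every toric divisorial valuation there has $v(xy)>v(x+y)$, so its centre lies on the strict transform of $\ell$. All further blow-ups therefore occur in that fibre, and Proposition 4.1 applies.

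### 5.2. Case (β)

**The quotient.** Each involution of $N$ fixes a line, its *mirror*, and one further point. All involutions of $N$ are conjugate.

Suppose $g\in N$ has order $n\ge3$ and is inverted by an involution $s$. Then $s$ fixes one of the isolated fixed points of $g$, since their number is odd. So $\langle g,s\rangle$ is linear, and $g=\mathrm{diag}(\zeta,\zeta^{-1},1)$ with $\zeta$ a primitive $n$-th root of unity. This covers all elements of order $\geq 3$ except those of order $7$. These are conjugate to their squares, so they have the form $\mathrm{diag}(\zeta,\zeta^2,\zeta^4)$.

Point stabilizers embed in $U(2)$. They contain no $(\mathbb Z/3)^2$, since no element of order three fixes a curve. By the subgroup lists of the four groups, they are cyclic or dihedral.

At a point with dihedral stabilizer of order $2n$, the quotient is smooth and the branch curve is $y^2=x^n$. The singular points of $X/N$ come from:

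- the isolated fixed points of involutions, when $|N|=18$;
- the two fixed points of $g$ exchanged by $s$, when the normalizer of $\langle g\rangle$ is dihedral;
- the fixed points of elements of order $7$.

We obtain the following table. Here $M$ is the number of mirrors, and $[a,b,\dots]$ is a resolution chain with self-intersections $-a,-b,\dots$.

| $N$ | order | $M$ | $n$ for the dihedral orbits | singularities of $X/N$ |
|---|---|---|---|---|
| $(\mathbb Z/3)^2\rtimes\{\pm1\}$ | 18 | 9 | 3, 3, 3, 3 | $[2]$ |
| $A_5$ | 60 | 15 | 2, 3, 5 | $[3,2]$, $[2,2]$ |
| $PSL_2(7)$ | 168 | 21 | 3, 4 | $[3,2,2]$, $[2,2]$, $[2]'$ |
| $A_6$ | 360 | 45 | 3, 3, 4, 5 | $[3,2]$, $[2]'$ |

Let $Z$ be the minimal resolution and $C\subset Z$ the image of the mirrors, an irreducible rational curve. The singularity $[2]'$ comes from a stabilizer $\mathbb Z/4$. Its exceptional curve $E'$ meets $C$ once, transversally. The other exceptional curves miss $C$. Put $E'=0$ in the first two rows.

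Let $E_1,E_2,\dots$ be the first chain listed in each row. Let $h\in H^2(Z;\mathbb Q)$ be induced by the class of a line, so that $h^2=1/|N|$. Then
$$K_Z=-(3+M)h-\sum e_iE_i,\qquad C=2Mh-\tfrac12E'.$$
The coefficients $(e_i)$ are $(0)$, $(\frac25,\frac15)$ and $(\frac37,\frac27,\frac17)$ for the chains $[2]$, $[3,2]$ and $[3,2,2]$.

By Lemma 2.2(3), $K_Z$ pairs negatively with a taming form. Since $b_1(Z)=0$, the manifold $Z$ is rational [Liu]. In the four rows, $b_2(Z)=2,5,7,4$.

**The ruling.** Put $L=-2K_Z-C$, and define $F$ and $S$ as follows.

| order | $F$ | $S$ |
|---|---|---|
| 18 | $3h-\frac12E_1$ | $E_1$ |
| 60 | $L-E_1-E_2=6h-\frac15(E_1+3E_2)$ | $E_2$ |
| 168 | $2L-2E_1-2E_2-E_3-E'=12h-\frac17(2E_1+6E_2+3E_3)$ | $E_2$ |
| 360 | $2L-2E_1-E_2-E'=12h-\frac15(2E_1+E_2)$ | $E_1$ |

Direct calculation gives
$$F^2=0,\qquad K_Z\cdot F=-2,\qquad F\cdot S=1,\qquad F\cdot C=3,$$
and $F$ is orthogonal to the other exceptional curves.

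The class $F$ is $G/N$-invariant and integral. In the first row, integrality holds because $Z$ has a class of square $-2$, so $Z=S^2\times S^2$. On a rational surface with $b_2\le9$, every integral class with $F^2=0$ and $K\cdot F=-2$ is a fibre class.

A curve not contracted in $X/N$ has positive $h$-degree, hence negative $K_Z$-degree. If its square is negative, it is therefore a $(-1)$-sphere. A fibre class pairs nonnegatively with such spheres and with curves of nonnegative square. So $F$ is nef and defines a ruling. Put $H=S\cup C$, a disjoint union.

**The special fibres.** The $b_2(Z)-2$ exceptional curves other than $S$ lie in fibres. By a rank count, each reducible fibre has exactly one further component. This is its only $(-1)$-sphere, so it has multiplicity at least two and meets at most two other components. The fibre must meet $S$ in an exceptional neighbour of $S$.

The only possible fibres are therefore $[3,1,2,2]$, with multiplicities $1,3,2,1$, and $[2,1,2]$, with multiplicities $1,2,1$. The first occurs once for $A_5$ and once for $PSL_2(7)$. The second contains $E'$, and occurs once for $PSL_2(7)$ and once for $A_6$.

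The degree three map from the normalization of $C$ to $B$ has total ramification $4$. A fibre $[3,1,2,2]$ contributes $2$. A fibre $[2,1,2]$ contributes at least $1$, and so does each singularity $y^2=x^n$ with $n$ odd. In every row these lower bounds already sum to $4$.

There is thus no further ramification. Each singularity $y^2=x^n$ lies on a smooth fibre that meets it with multiplicity two, and gives a pole of $j$ of order $n$. Also $C$ avoids the nodes of the reducible fibres.

Contract the exceptional chains in a reducible fibre. It becomes a fibre of multiplicity $m=3$ or $2$. Extracting an $m$-th root of the base coordinate gives $\Delta\times\mathbb P^1$ with four disjoint sections. So it is a cone point of order $m$. We obtain:

| order | pole orders | cone orders | $d$ | $\chi(O)$ |
|---|---|---|---|---|
| 18 | 3, 3, 3, 3 | none | 12 | $-2$ |
| 60 | 2, 3, 5 | 3 | 10 | $-5/3$ |
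| 168 | 3, 4 | 2, 3 | 7 | $-7/6$ |
| 360 | 3, 3, 4, 5 | 2 | 15 | $-5/2$ |

In each row $\chi(O)=-d/6$. Proposition 4.1 completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

For $\mathbb{CP}^2$, use Theorem A. Otherwise fix $F$ as in Lemma 3.1. Let $G=\langle g\rangle$ have order $r$, and choose an invariant $\omega$-tame $J$ with its ruling $\pi:X\to B$. Every negative curve is invariant, since $g$ is homologically trivial.

It suffices to deform $J$, in class $[\omega]$, to a projective structure with an algebraic $\mathbb C^*$-action containing $G$. We can then average a taming form over $S^1$ and apply Moser's argument. The resulting circle action has fixed points, so in dimension four it is Hamiltonian [MS].

The following observation controls the class.

**(∗)** *Let $D$ have normal crossings. Suppose $(X,J,D)$ deforms to a projective structure $I$ with an algebraic torus action, and every invariant irreducible curve is homologous to a component of $D$. Then the deformation can be taken in any $G$-invariant class $a$ that tames $J$.*

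Indeed, every curve degenerates under the torus to an invariant one. So the components of $D$ generate the cone of curves, and they span $H^2$. The class $a$ is positive on them, so it is ample by Kleiman's criterion. It is therefore a Kähler class, and lies in the interior of that cone. Lemma 2.4 applies.

**Step 1: $g$ acts trivially on $B$.** Assume $r>2^{b_2(X)}$. The group acts faithfully on each smooth fibre. Since $r\geq3$, the two fixed points in a fibre are distinguished by their rotation angles. As in [LiZ], they form two disjoint sections $S_\pm$.

Apply Proposition 3.3 with $H=S_+\cup S_-$. Let $D$ consist of $H$, the reducible fibres and one smooth fibre. The resulting surface $(X,I)$ is obtained by blowing up $G$-fixed points from a bundle $\mathbb P(\mathcal O\oplus\mathcal L)$. On that bundle, $G$ lies in the fibrewise $\mathbb C^*$.

A blow-up at a $\mathbb C^*$-fixed point at most doubles the largest absolute weight. So, inductively, all finite stabilizers have order less than $r$, and each centre is $\mathbb C^*$-fixed. Thus $\mathbb C^*$ acts on $(X,I)$, and (∗) applies to any taming class.

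**Step 2: otherwise there is an invariant cycle of spheres.** Suppose $g$ acts nontrivially on $B$. It has a fixed point there and acts trivially on $H_1(B)$. By Lefschetz, $B=S^2$ and there are two fixed points $0,\infty$. All reducible fibres lie over them. Straighten near both fibres.

We construct two disjoint invariant sections. Contract to a sphere bundle. If it is the trivial bundle, perform an elementary transformation at a fixed point. The nontrivial bundle has a unique negative section, which is invariant. Its strict transform $S\subset X$ has $S^2\le0$.

Now contract instead all fibre components of $X$ that miss $S$. Perform elementary transformations at fixed points off $S$ until $S^2=1$. The negative section then has class $S-kF$ with $k\geq1$. Positivity of intersections forces $k=1$, so it is disjoint from $S$. Let $S'\subset X$ be its strict transform.

Let $\Xi$ be the cycle formed by $S$, $S'$ and the chains joining them in the two fibres, and straighten near it. Every reducible fibre contains a $(-1)$-sphere that does not meet both sections. Contracting such spheres shows that $X$ arises from a bundle with two disjoint sections, first by blow-ups at nodes of the cycle and then by other blow-ups.

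The first stage defines a toric fan, whose rays $u$ index the components $\Xi_u$. The number $\Xi_u^2$ has its toric value unless a fibre component outside $\Xi$ is attached to $\Xi_u$. In that case $g$ fixes three points of $\Xi_u$, and so fixes it pointwise.

*Only finitely many fans occur for the given $(X,\omega)$.* To see this, note that $F^\perp/F$ is negative definite. So the equations $S\cdot F=1$ and $S^2+K\cdot S=-2$ have finitely many solutions modulo $F$. The inequalities $\omega(S)>0$ and $S^2\le0$ then leave finitely many classes $S$. The number of blow-ups is bounded by $b_2(X)$.

**Step 3: no component of $\Xi$ is fixed pointwise.** Then there are no fibre components outside $\Xi$ over $0$ and $\infty$. Proposition 3.3, with $H=S\cup S'$, gives a toric surface with boundary $\Xi$. Since $g$ preserves each boundary component, it lies in the torus. Having finite order, it lies in a one-parameter subgroup. Apply (∗).

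**Step 4: some $\Xi_v$ is fixed pointwise.** Blow up nodes until $-v$ is also a ray, obtaining $\tilde X$. Fix one way of doing this for each of the finitely many pairs of a fan and a ray. Take $r$ larger than all the resulting numbers $2^{b_2(\tilde X)}$ and $|\det(v,u)|$.

Let $v=u_0,u_1,\dots,u_{k+1}=-v$ be consecutive rays on either side of $\mathbb Rv$. Put $m_i=|\det(v,u_i)|$, and let $\zeta$ be the primitive $r$-th root by which $g$ rotates the normal bundle of $\Xi_v$.

The toric relation is $m_{i+1}=-\Xi_{u_i}^2m_i-m_{i-1}$. The rotation exponents along a chain of invariant spheres satisfy the same recursion. By induction, $g$ rotates $\Xi_{u_i}$ by $\zeta^{m_i}\ne1$ for $1\le i\le k$, and so $\Xi_{u_i}^2$ does have its toric value.

Therefore $F'=\sum_{i=1}^km_i\Xi_{u_i}$ is a nef fibre class, and $\Xi_v$ is a section of its ruling. So $g$ acts trivially on the base of this new ruling. The cycle $\Xi$ consists of two of its fibres and its two fixed sections.

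Straighten near the reducible fibres of $F'$, relative to $\Xi$. Apply Step 1 to $\tilde X$, using a taming class that pushes forward to $[\omega]$; it exists by Lemma 2.2(3). The divisor $D$ of Step 1 contains the exceptional curves of $\tilde X\to X$. Lemma 2.3 gives the required deformation of $X$, and the $\mathbb C^*$-action descends. ∎

## 7. Proof of Theorem C

We combine blow-ups along an isotropy sphere, as in [CK2], with an area count of the kind used in [KK]. The size of a blow-up is the area of its exceptional sphere.

**A circle action with an isotropy sphere.** Start with $S^2\times S^2$, with both factors of area $1$, and rotate the first factor. Blow up equivariantly at a point of one fixed sphere, with size $b_1<1/3$. This creates an isolated fixed point with weights $(1,-1)$.

Blowing up a point with weights $(1,-k)$ creates a sphere with stabilizer $\mathbb Z/(k+1)$ and a point with weights $(1,-k-1)$. Do this $r-1$ times, with small sizes $b_2>\dots>b_r$ less than $b_1$.

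We obtain a Hamiltonian $S^1$-manifold $Y$ with $\chi(Y)=r+4$. It has two fixed spheres $S_\pm$ of total area $2-b_1$, and a sphere with stabilizer $\mathbb Z/r$. Choose a point $p$ on the latter. Let $\phi_t$, $0\le t\le1$, be the action of $e^{2\pi it/r}$, and put $g=\phi_1$.

**A better isotopy.** The manifold $U=Y\setminus(S_+\cup S_-)$ is simply connected. Indeed, its fundamental group is generated by a meridian, which bounds a disc in the first exceptional sphere.

Choose a Darboux chart $\iota$ at $p$ in which $g=R_\theta:=\mathrm{diag}(1,e^{i\theta})$. Then
$$\gamma_t=\phi_t\circ\iota\circ R_{-t\theta}$$
is a loop of germs of symplectic embeddings $(\mathbb C^2,0)\to U$. Such germs retract onto the symplectic frame bundle of $U$, whose fundamental group is a quotient of $\pi_1U(2)$. After adding a multiple of $2\pi$ to $\theta$, the loop is contractible.

Apply Hamiltonian isotopy extension to a null-homotopy. This gives a loop $h_t$ of compactly supported Hamiltonian diffeomorphisms of $U$, based at the identity, with $h_t\iota=\gamma_t$ near $0$.

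Then $\psi_t=h_t^{-1}\phi_t$ joins the identity to $g$. It equals $\phi_t$ near $S_\pm$. In the chart $\iota$, it equals $R_{t\theta}$ on a product of two discs of some area $\epsilon>0$.

**The manifold.** Choose discs in $S_+$ and $S_-$ of total area $2-b_1-\epsilon/2$. Add the fixed disc of area $\epsilon$ through $p$. Each of these three discs has a product neighbourhood on which $\psi_t$ rotates the second factor.

For small $\delta<b_r$, choose in them $n$ disjoint subdiscs of area slightly more than $\delta$, where
$$n\delta\ge2-b_1+\epsilon/2-3\delta.$$
Over these subdiscs lie $n$ disjoint balls of size $\delta$. Every $\psi_t$ preserves each ball and is unitary near it. Take $\delta$ so small that $(r+7)\delta<\epsilon/2$. Then
$$(n-r-4)\delta>2-b_1.\tag{7.1}$$

Let $X$ be the blow-up of $Y$ along these balls. The isotopy $\psi_t$ lifts to a symplectic isotopy of $X$. Since $X$ is simply connected, the lift of $g$ is a Hamiltonian diffeomorphism of order $r$.

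**There is no circle action.** Let $A_1,A_2$ be the classes of the two factors, and let $E_i$ be the $r+n$ blow-up classes. Any other exceptional class has the form $xA_1+yA_2-\sum m_iE_i$, with $m_i\ge0$ and $\sum m_i=2(x+y)-1$. Its area is at least
$$(x+y)(1-2b_1)>b_1.$$
So the exceptional classes of minimal area are the smallest of the $E_i$. The same holds after each blow-down.

Suppose $X$ has an effective symplectic circle action, which is necessarily Hamiltonian. By [Pi, Lemma 1.2], applied to an invariant $J$, the minimal exceptional classes are represented by invariant spheres. Blow down the $n$ spheres of size $\delta$ equivariantly, obtaining an $S^1$-manifold $Y'$. Then blow down the spheres of sizes $b_r,\dots,b_1$ in turn. We reach a circle action on the monotone $S^2\times S^2$. It preserves the two rulings of an invariant $J$, so its fixed set is four points or two spheres of area $1$.

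A Hamiltonian circle action on a four-manifold has at most two fixed surfaces, at the extrema of the moment map [Ka]. In the first case, the fixed surfaces of $Y'$ arise from exceptional spheres, and have total area at most $2b_1$. In the second case, the first blow-up removes area $b_1$ from the two fixed spheres, and later blow-ups do not increase their area. In both cases the fixed surfaces of $Y'$ have total area at most $2-b_1$.

But $Y'$ contains $n$ disjoint invariant balls of size $\delta$, centred at fixed points. At most $\chi(Y')=r+4$ of the centres are isolated fixed points. Each other ball contains a fixed disc of area $\delta$. This contradicts (7.1). ∎

## References

- [BSWX] S. Bai, E. Shelukhin, N. Wilkins, G. Xu, *Quantum Steenrod powers and Hamiltonian maps*, arXiv:2607.25960.
- [Ch] W. Chen, *Group actions on 4-manifolds: some recent results and open questions*, arXiv:0912.2662.
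- [CLW] W. Chen, T.-J. Li, W. Wu, *Symplectic rational G-surfaces and equivariant symplectic cones*, J. Differential Geom. 119 (2021).
- [CK1] R. Chiang, L. Kessler, *Cyclic actions on rational ruled symplectic four-manifolds*, arXiv:1903.11475.
- [CK2] R. Chiang, L. Kessler, *Homologically trivial symplectic cyclic actions need not extend to Hamiltonian circle actions*, arXiv:1903.11568.
- [DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).
- [DI] I. Dolgachev, V. Iskovskikh, *Finite subgroups of the plane Cremona group*, Progr. Math. 269 (2009).
- [Ed] A. Edmonds, *Deformation of maps to branched coverings in dimension two*, Ann. of Math. 110 (1979).
- [Go] R. Gompf, *Toward a topological characterization of symplectic manifolds*, J. Symplectic Geom. 2 (2004).
- [HL] I. Hambleton, R. Lee, *Finite group actions on $P^2(\mathbb C)$*, J. Algebra 116 (1988).
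- [Ka] Y. Karshon, *Periodic Hamiltonian flows on four dimensional manifolds*, Mem. Amer. Math. Soc. 141 (1999).
- [KK] Y. Karshon, L. Kessler, *Circle and torus actions on equal symplectic blow-ups of $\mathbb{CP}^2$*, Math. Res. Lett. 14 (2007).
- [LLW] J. Li, T.-J. Li, W. Wu, *Symplectic Torelli groups of rational surfaces*, preprint (2022).
- [LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).
- [LZ] T.-J. Li, W. Zhang, *J-holomorphic curves in a nef class*, arXiv:1210.3337.
- [LiZ] N. Lindsay, W. Zhang, *Periodic symplectic and Hamiltonian diffeomorphisms on irrational ruled surfaces*, arXiv:2411.18580.
- [Liu] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).
- [Ma] A. Marden, *Isomorphisms between Fuchsian groups*, Lecture Notes in Math. 505 (1976).
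- [Mc1] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).
- [Mc2] D. McDuff, *Immersed spheres in symplectic 4-manifolds*, Ann. Inst. Fourier 42 (1992).
- [Mc3] D. McDuff, *From symplectic deformation to isotopy*, in Topics in Symplectic 4-Manifolds (1998).
- [MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford (2017).
- [Pi] M. Pinsonnault, *Maximal compact tori in the Hamiltonian groups of 4-dimensional symplectic manifolds*, arXiv:math/0612565.
- [Ri] R. Richberg, *Stetige streng pseudokonvexe Funktionen*, Math. Ann. 175 (1968).
- [Siu] Y.-T. Siu, *Every Stein subvariety admits a Stein neighborhood*, Invent. Math. 38 (1976).
- [Wi] D. Wilczyński, *Group actions on the complex projective plane*, Trans. Amer. Math. Soc. 303 (1987).
- [Zh] W. Zhang, *Moduli space of J-holomorphic subvarieties*, Selecta Math. 27 (2021).
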